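\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\G{\mathcal G}
\def\eps{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Tangencies and the absence of robust chaos]{Homoclinic tangencies and the absence of robust chaos for H\'enon attractors in the $C^r$ topology, $r<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider dissipative diffeomorphisms of the plane with constant Jacobian and a trapping disc, such as H\'enon maps with $0<|b|<1$ that have an attractor. Nothing is assumed about the size of the Jacobian, Lyapunov exponents, or the recurrence of critical orbits. For every $r<2$ we prove:
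\begin{enumerate}
\item If the stable manifold of a saddle turns back inside arbitrarily small rectangles of a hyperbolic set containing that saddle, then the map is a $C^r$ limit of maps with a homoclinic tangency.
\item No attractor is $C^r$ robustly chaotic, where chaotic means that the stable manifold cuts every subcontinuum of the attractor. In particular, no chaotic H\'enon attractor is $C^r$ structurally stable.
\end{enumerate}
No closing lemma is used. A fixed point theorem places the perturbation along a homoclinic orbit of the perturbed map itself, in a way that would give a lobe negative area.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{H\'enon attractors}
The maps $F_{a,b}(x,y)=(1+y-ax^2,bx)$ were proposed by H\'enon \cite{H} as a model of dissipative chaos. Benedicks and Carleson \cite{BC}, Mora and Viana \cite{MV}, and Wang and Young \cite{WY} constructed strange attractors for sets of parameters of positive measure with $|b|$ very small. For the Wang--Young parameters, Boro\'nski and \v{S}timac \cite{BS2} proved the pruning front conjecture and showed that a set of kneading sequences classifies the dynamics.

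A classification raises the question of whether a class can be open. Can a chaotic attractor survive all small perturbations, or can its kneading data always be changed? For the Benedicks--Carleson parameters, Ures \cite{U} showed that there are homoclinic tangencies arbitrarily close. This relies on the exponential growth of derivatives along critical orbits, which is built into the choice of parameters. Such growth is not known for a general H\'enon attractor, including the one at $(a,b)=(1.4,0.3)$.

\subsection{Robust chaos in dimension 1}
For interval maps, chaos is never robust, because hyperbolic maps are dense. This is due to Jakobson \cite{J} in the $C^1$ topology, to Shen \cite{Sh} in $C^2$ (after work of Blokh and Misiurewicz \cite{BM}), and to Kozlovski, Shen and van Strien \cite{KSS} in every smoothness class. Below $C^2$ the problem is much easier, since a small perturbation can change the curvature at a critical point at will, and there are only finitely many critical points to deal with.

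\subsection{The conjectures of Palis and Smale}
On surfaces, Palis \cite{P} conjectured that every diffeomorphism is a $C^r$ limit of hyperbolic ones or of ones with a homoclinic tangency. The stability conjecture of Palis and Smale says that $C^r$ structural stability implies hyperbolicity. For $r=1$ these are theorems of Pujals and Sambarino \cite{PS} and of Ma\~n\'e \cite{Ma}. A proof of the $C^1$ density of hyperbolicity on surfaces has recently been announced \cite{Shi}; as noted there, its perturbations are not small in any $C^{1+\eps}$. Pujals and Rodriguez Hertz \cite{PRH} and Crovisier and Pujals \cite{CP} defined critical points for surface maps, and \cite{CP} describes the case where they are not recurrent.

For $r>1$ the obstacle is recurrence. The critical set of an attractor is typically a Cantor set. A perturbation made near one critical point is met again, at every scale, by the orbit that it was meant to move, and these later visits may cancel its effect. We show how to get around this for all $r<2$.

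\subsection{Statement of results}
Throughout, $f$ is a $C^2$ diffeomorphism of $\R^2$ with
\[
\det Df\equiv J,\qquad 0<|J|<1,
\]
and $D$ is a closed topological disc with $f(D)\subset\Int D$. We write $\Lambda=\bigcap_{n\ge0}f^n(D)$. We fix a hyperbolic periodic saddle $p\in\Lambda$, and $W^s$, $W^u$ are the stable and unstable manifolds of its orbit. A \emph{tangency} is a point where $W^s$ and $W^u$ are tangent. For a nearby map, the same notions refer to the continuation of $p$.

For $1<r<2$, $C^r$ means $C^1$ with $(r-1)$-H\"older derivative. A \emph{perturbation} of $f$ is a diffeomorphism with Jacobian $J$ that agrees with $f$ outside a compact set.

\subsubsection{Folded rectangles and tangencies}
A \emph{lobe} is a closed disc bounded by an arc $\gamma\subset W^u$ and an arc $\sigma\subset W^s$ that meet only at their common endpoints. We call $\gamma$ and $\sigma$ its \emph{sides} and the endpoints its \emph{corners}.

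Let $K\subset\Lambda$ be a hyperbolic set of saddle type that contains $p$. Two nearby points $x,x'\in K\cap W^s\cap W^u$ that are not on a common local leaf span a \emph{rectangle} $Q(x,x')$, bounded by arcs of their local stable and unstable manifolds. The rectangle is \emph{folded} if it contains a lobe whose unstable side lies in an unstable side of the rectangle. In the language of kneading theory, a stable arc turns back between two leaves with a long common past, so the pruning front has a step between these leaves.

\begin{theorem}\label{thm:tangency}
Let $1<r<2$. There are $\eta_0,C,\nu>0$, depending on $f$, $D$, $p$, $K$ and $r$, with the following property. If $K$ has a folded rectangle of diameter $\eta\le\eta_0$, then some perturbation $g$ of $f$, as smooth as $f$, has a tangency and satisfies $\|g-f\|_{C^r}\le C\eta^{\nu}$.
\end{theorem}

The hypothesis concerns finitely many compact arcs. It says nothing about where the fold goes under iteration. Letting $\eta\to0$ gives a dichotomy.

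\begin{cor}\label{cor:dichotomy}
At least one of the following holds.
\begin{enumerate}
\item For every $r<2$, $f$ is a $C^r$ limit of perturbations with a tangency.
\item For every hyperbolic set $K$ as above, no sufficiently small rectangle of $K$ is folded.
\end{enumerate}
\end{cor}

If $f$ is $C^\infty$ and (1) holds, then by Newhouse's theorem \cite{N,PT} $f$ is also a $C^r$ limit of diffeomorphisms with infinitely many sinks.

\subsubsection{Chaotic attractors}
A \emph{cut} is a compact arc $\tau\subset W^s$ with both endpoints outside $D$. Since $D$ is simply connected, the mod $2$ intersection number of $\tau$ with a path in $D$ depends only on the endpoints of the path, provided they are not on $\tau$. If this number is $1$, we say that $\tau$ \emph{splits} the two endpoints, and that it splits every set containing them. Splitting persists under $C^0$ small changes of $\tau$ and of the two points.

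\begin{df}\label{df:chaotic}
The map $f$ is \emph{chaotic} if every nondegenerate continuum in $\Lambda$ is split by a cut.
\end{df}

For a unimodal map, the analogous condition is that preimages of the fixed point are dense. In the plane it is a form of the separation property behind the tree model of \cite{BS1} and the coding of Wang--Young attractors in \cite[Lemma 4.1]{BS2}. It is purely topological.

\begin{theorem}\label{thm:robust}
For every $r<2$, $f$ is a $C^r$ limit of perturbations that are not chaotic. If $f$ is chaotic, then there is no conjugacy between $f$ and any of these perturbations, defined near their attractors, that takes $p$ to its continuation. In particular, a chaotic map is not $C^r$ structurally stable.
\end{theorem}

For a chaotic map, a single ordinary fold is enough to obtain tangencies. In the next statement $p$ is a fixed point, so the two sides of $W^u$ correspond to the two branches of $W^s$.

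\begin{cor}\label{cor:fold}
Let $f$ be chaotic, with $p$ fixed. Let $\alpha$ be an arc disjoint from $W^s$, and let $c\in W^u$ be an interior point of $\alpha$. Suppose that near $c$ the set $\alpha\smallsetminus\{c\}$ lies strictly on one side of the local arc of $W^u$ through $c$, and that the branch of $W^s$ on that side meets $W^u$. Then for every $r<2$, $f$ is a $C^r$ limit of perturbations with a tangency.
\end{cor}

For example, $\alpha$ may be a strong stable manifold with a quadratic contact at a critical point $c\notin W^s$. The orbit of $c$ may be recurrent and have zero Lyapunov exponent, and the other critical points are unrestricted.

\subsubsection{The method}
Suppose that no nearby map has a tangency. Then each lobe has a continuation, with a fixed orientation. Its signed area is a sum over the orbits of its corners, and the $n$th term measures how much the map bends the chord between the corners at time $n$. This is a dissipative variant of the action formula of MacKay, Meiss and Percival \cite{MMP}.

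Below $C^2$, a small twist centred at a corner bends a short chord far more than $f$ does, in whichever direction we like. Adding twists moves the corners in a way that we cannot estimate. We therefore use Schauder's theorem to find a map whose twists are centred on the orbit of \emph{its own} corner. Dissipation gives the twists at different times different scales, so they hardly interact. The area of the lobe then comes out negative.

The dominant time in the sum is chosen much as critical points are in \cite{PRH,CP}. Lemma \ref{lem:return} is a quantitative relative of the fact, recorded in \cite{CP}, that a periodic critical point of a dissipative map is a sink. We have not seen the fixed point argument elsewhere.

\subsubsection{What is not proved}
These results do not settle the conjectures of Palis and Smale. We do not show that alternative (2) of Corollary \ref{cor:dichotomy} leads to hyperbolicity, or that the maps in Theorem \ref{thm:robust} have sinks. Our perturbations leave the H\'enon family. The proofs use both $r<2$ and the constancy of the Jacobian.

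\section{Preliminaries}

\subsection{Continuation of lobes}\label{ss:cont}
In this subsection $f$ has no tangency. The \emph{branches} are the components, in the intrinsic topology, of $W^s$ and $W^u$ with the orbit of $p$ removed. A branch is \emph{active} if it contains a point of $W^s\cap W^u$. Choose one such reference point on each active branch. These finitely many transverse intersections persist on a $C^1$ neighborhood $\mathcal U$ of $f$.

For $g\in\mathcal U$, the active branches are by definition the continuations of the active branches of $f$. Let $\mathcal T(g)$ consist of the periodic orbit and all intersections of active stable branches with active unstable ones.

\begin{lem}\label{lem:cont}
Let $\G\subset\mathcal U$ be a connected set that contains $f$ and contains no map with a tangency. Then there are bijections $\mathcal T(f)\to\mathcal T(g)$, $x\mapsto x(g)$, which are continuous in $g\in\G$ and preserve the branches and the order along them.
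\end{lem}

\begin{proof}
Let $k$ be twice the period of $p$. Let $W^s_N(g)$ be the union of the closed arcs of the active stable branches between the periodic orbit and the $g^{-kN}$-images of the reference points. Define $W^u_N(g)$ in the same way with $g^{kN}$. These arcs vary continuously in the $C^1$ topology and exhaust the active branches.

The set $W^s_N(g)\cap W^u_N(g)$ is finite and consists of transverse intersections. As $g$ varies, no intersection can enter or leave through an endpoint, because the endpoints are themselves persistent transverse intersections. Hence the number of intersections and their orders along the branches are locally constant, and so constant on $\G$. Each point is determined by its branch and its rank on that branch, which defines $x(g)$.
\end{proof}

Thus arcs of $W^s$ and $W^u$ with endpoints in $\mathcal T(f)$ have continuations, and their pattern of intersections does not change. A lobe $L$ continues to a lobe $L(g)$ with the same orientation. If the interior of one such arc lies inside a disc bounded by others, then this remains true for all $g\in\G$.

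\subsection{Perturbations at a tangency}

\begin{lem}\label{lem:local}
Let $1<r<s<2$, and let $g$ be a $C^s$ perturbation of $f$ with a tangency.
\begin{enumerate}
\item If $g_j\to g$ in $C^1$, then there are compactly supported area preserving diffeomorphisms $h_j\to\id$ in $C^\infty$ such that $h_j\circ g_j$ has a tangency for all large $j$.
\item The map $g$ is a $C^r$ limit of perturbations for which $W^s\cap W^u$ contains an arc.
\end{enumerate}
\end{lem}

\begin{proof}
The point of tangency is not recurrent. So it has a small neighborhood $V$, and lies on short arcs $\gamma\subset W^u$ and $\sigma\subset W^s$, such that $g^{-n}(\gamma)$ and $g^n(\sigma)$ stay away from $\overline V$ for $n\ge1$. If $h$ is supported in $V$, then $h(\gamma)$ is an unstable arc of $h\circ g$ and $\sigma$ is a stable arc.

(1) The same holds for $g_j$, with arcs converging in $C^1$ to $\gamma$ and $\sigma$. Rigid motions tending to the identity make these arcs tangent. Cut off their Hamiltonians in $V$.

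(2) In orthonormal coordinates at the tangency, $\gamma$ and $\sigma$ are graphs of $C^s$ functions $u$ and $v$ that vanish to first order at $0$. Let $\psi$ be a smooth bump function equal to $1$ on $[-1,1]$, and take the Hamiltonian
\[
\psi(x/t)\,\psi(y/t)\int_0^x(v-u).
\]
Its vector field is $(0,v-u)$ on $[-t,t]^2$. As $t\to0$ this field is bounded in $C^s$ and tends to $0$ in $C^0$. So the time-one map tends to the identity in $C^r$, and it takes an arc of $\gamma$ into $\sigma$.
\end{proof}

\subsection{Winding numbers}
For a closed piecewise $C^1$ curve $\Gamma$, let $w(\Gamma)\in L^1(\R^2)$ be its winding number. It is additive in $\Gamma$ and vanishes outside the convex hull of $\Gamma$. For a diffeomorphism $F$ put $F_*w=\sgn(\det DF)\,w\circ F^{-1}$, so that $w(F(\Gamma))=F_*w(\Gamma)$. If $\det DF$ is constant, then $F_*$ multiplies the $L^1$ norm by $|\det DF|$.

If $\alpha,\alpha':[0,1]\to\R^2$ are $\ell$-Lipschitz paths with the same endpoints, then
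\begin{equation}\label{eq:homotopy}
\|w(\alpha-\alpha')\|_1\le\ell\,\sup|\alpha-\alpha'|.
\end{equation}
Indeed, almost everywhere $|w|$ is at most the number of preimages under the straight line homotopy, and the area formula applies.

For an oriented segment $c$, let $F[c]$ be the segment joining the images of its endpoints. The bending of $c$ by $F$ is recorded by
\[
S(F,c)=w\big(F(c)-F[c]\big).
\]
If $F$ is $C^2$, then \eqref{eq:homotopy} gives, with norms taken along $c$,
\begin{equation}\label{eq:sliver}
\|S(F,c)\|_1\le\Lip(F)\,|c|\,\min\big\{|c|^2\|D^2F\|_\infty,\ 2\|F-\id\|_\infty\big\}.
\end{equation}

\section{Twists}\label{sec:twists}

Fix $1<r<s<2$ and put
\[
q=1+s\in(2,3),\qquad \beta=|J|^{1/q}\in(|J|,1).
\]
Fix a closed square $B$ with $D\subset\Int B$. The letter $C$ stands for constants that may depend on $f,D,B,p,r,s$, but not on the small number $\delta$ below or on any lobe.

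\subsection{The family of perturbations}
Fix a smooth function $\varphi:[0,\infty)\to[0,1]$ that vanishes on $[0,\frac14]\cup[3,\infty)$, is nondecreasing on $[0,2]$, and equals $1$ on $[\frac12,2]$. For $z\in\R^2$, $\varrho>0$ and $|a|\le1$, let $T(z,\varrho,a)$ be the map that rotates the circle of radius $t$ about $z$ by the angle
\[
a\,\varrho^{s-1}\varphi(t/\varrho).
\]
For $\varrho=0$ it is the identity. This is a smooth area preserving diffeomorphism, supported within distance $3\varrho$ of $z$. For $\varrho\le1$,
\begin{equation}\label{eq:twist}
\|D^k(T(z,\varrho,a)-\id)\|_\infty\le C\varrho^{s-k},\qquad k=0,1,2.
\end{equation}
Let $\G_\delta$ be the set of all maps
\begin{equation}\label{eq:family}
g=f\circ T(z_0,\varrho,a_0)\circ T(z_1,\varrho\beta,a_1)\circ T(z_2,\varrho\beta^2,a_2)\circ\cdots
\end{equation}
with $0\le\varrho\le2\delta$, $z_j\in B$ and $|a_j|\le1$.

\begin{lem}\label{lem:family}
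For small $\delta$ the following hold.
\begin{enumerate}
\item Every $g\in\G_\delta$ is a perturbation of $f$ with $g(D)\subset\Int D$, and $g^{\pm1}$ are uniformly bounded in $C^s$ on $B$.
\item $\|g-f\|_{C^r}\le C\delta^{s-r}$, and the finite compositions in \eqref{eq:family} converge to $g$ in $C^r$.
\item $\G_\delta$ contains $f$, and is compact and connected in the $C^1$ topology.
\item Any tail of the twists in \eqref{eq:family} is $2$-bi-Lipschitz. If its first radius is $\varrho'$, it moves points by at most $C\varrho'^{\,s}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\varrho_j=\varrho\beta^j$. By \eqref{eq:twist}, the $C^1$ distances of the twists from the identity sum to at most $C\delta^{s-1}$. This gives (4) and the convergence in $C^1$, uniformly in the parameters. So $g$ depends continuously on the parameters in the product topology, which gives (3).

Let $h$ be the composition of the twists, or of finitely many initial ones, and let $|z-z'|=t$. The chain rule gives
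\[
\|Dh(z)-Dh(z')\|\le C\sum_j\min\{\varrho_j^{s-1},\varrho_j^{s-2}t\}\le Ct^{s-1},
\]
and (1) follows. Since $\|g-f\|_{C^0}\le C\delta^s$, interpolation between $C^0$ and $C^s$ gives the estimate in (2), and likewise the convergence.
\end{proof}

\subsection{Close returns}
Twists of comparable size will belong to nearby times, so they can overlap only if the orbit is nearly periodic. The next lemma shows that the chord is then too short to matter.

Let $\Theta\ge\max\{2,1/\beta\}$ bound the Lipschitz constants of $g^{\pm1}$ and the H\"older constants of $Dg^{\pm1}$ on $B$, for all $g\in\G_\delta$. Choose $M\ge2$ with $\Theta^{2/M}\le\beta^{-1/8}$.

\begin{lem}\label{lem:return}
There is $\kappa>0$ with $\kappa\log\Theta\le\frac14$ such that the following holds for small $\delta$. Let $0<\varrho\le\delta$ and $N=N(\varrho)=\lfloor\kappa\log(1/\varrho)\rfloor$. Let $g\in\G_\delta$, let $x\in W^s\cap W^u$ for $g$, and let $y$ satisfy
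\[
|g^j(x)-g^j(y)|\le\varrho\beta^j\qquad\text{for }|j|\le N.
\]
If $|g^k(x)-x|\le\varrho^{1/2}$ for some $k$ with $1\le|k|\le N/M$, then
\[
|x-y|\le C\varrho\beta^{N/8}.
\]
\end{lem}

\begin{proof}
The whole orbit of $x$ lies in $D$. Replacing $k$ by $|k|$ costs a factor $\Theta^N$ in the return distance, so let $k>0$. Put $i=\lfloor N/k\rfloor$, so that $N/2\le ik\le N$, and put $A=Dg^k(x)$.

If $\kappa$ is small, then the points $g^{jk}(x)$ with $|j|\le i$ are within $N\Theta^{2N}\varrho^{1/2}\le\varrho^{1/3}$ of $x$. Let $V$ be the closed ball of radius $\varrho^{1/4}$ about $x$. For $z\in V$, the points $g^{jk}(z)$ are within $2\Theta^N\varrho^{1/4}$ of $x$. By the chain rule, and for $\kappa$ small,
\begin{equation}\label{eq:nearlinear}
\|Dg^{\pm ik}(z)-A^{\pm i}\|\le\Theta^{CN}\varrho^{(s-1)/4}\le\Theta^{-N}\qquad(z\in V).
\end{equation}
Let $\lambda,\mu$ be the eigenvalues of $A$, with $|\lambda|\ge|\mu|$.

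Suppose that $|\lambda|\le\beta^{k/2}$. Putting $A$ in triangular form, we get
\[
\|A^i\|\le|\lambda|^i+i\|A\|\,|\lambda|^{i-1}\le2N\Theta^{2k}\beta^{ik/2}\le2N\beta^{N/8}\le\tfrac14 .
\]
By \eqref{eq:nearlinear}, $g^{ik}$ contracts distances in $V$ by the factor $\frac12$. It moves $x$ by at most $\varrho^{1/3}$, so it maps $V$ into itself. Then $x$ converges to a sink, which contradicts $x\in W^s$.

So $|\lambda|>\beta^{k/2}$, and $|\mu|=\beta^{qk}/|\lambda|<\beta^{3k/2}$. The eigenvalues are real, and the two eigenprojections have norm at most $C\Theta^{2k}\le C\beta^{-N/8}$. Write $e=y-x=e_\lambda+e_\mu$ accordingly. The hypothesis and \eqref{eq:nearlinear} give $|A^{\pm i}e|\le2\varrho\beta^{\pm ik}$. Therefore
\[
|e_\lambda|\le C\beta^{-N/8}\,\varrho\beta^{ik}\,|\lambda|^{-i},\qquad
|e_\mu|\le C\beta^{-N/8}\,\varrho\beta^{-ik}\,|\mu|^{i}.
\]
Both are at most $C\varrho\beta^{-N/8}\beta^{ik/2}\le C\varrho\beta^{N/8}$.
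\end{proof}

\section{Lobes cannot stay small}\label{sec:main}

Both theorems follow from the next proposition.

\begin{prop}\label{prop:main}
Suppose that $f$ has no tangency. There is $\delta_0>0$ with the following property. Let $\delta\le\delta_0$, and suppose that no map in $\G_\delta$ has a tangency. Let $L$ be a lobe of $f$ with corners $x,y$, and put
\[
\ell_n(g)=|g^n(x(g))-g^n(y(g))|.
\]
Then both of the following statements are false.
\begin{enumerate}
\item[(A)] For every $g\in\G_\delta$ and every $n\in\Z$ we have $\ell_n(g)\le\delta^{3/2}$.
\item[(B)] For every $g\in\G_\delta$ we have $L(g)\subset D$, $\diam L(g)\le\delta^2$, and $\ell_n(g)\le\delta^{3/2}$ for all $n\le0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\delta_0$ so small that $\G_\delta\subset\mathcal U$, so that Lemma \ref{lem:cont} applies. Assume that (A) or (B) holds. Orient both sides $\gamma,\sigma$ of $L(g)$ from $x(g)$ to $y(g)$. Then
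\[
w(\gamma-\sigma)=\eps\,\mathbf 1_{L(g)},
\]
where $\eps=\pm1$ does not depend on $g$.

\medskip
\noindent\textbf{(1) The fixed point.}
Put
\[
R(g)=\max_{n\in\Z}\beta^{-n}\ell_n(g).
\]
The periodic orbit is a saddle, so its stable rate per iterate is less than $|J|$, and $|J|<\beta$. Hence the terms tend to $0$ as $n\to+\infty$. They also tend to $0$ as $n\to-\infty$, since $W^u\subset D$. The convergence is locally uniform in $g$, so $R$ is continuous and positive on $\G_\delta$.

Let $\hat R=R$ if we are assuming (A), and $\hat R=\min\{R,\delta\}$ if we are assuming (B). Let $I=\hat R(\G_\delta)$, a compact interval in $(0,\infty)$. Let $\chi:[0,\infty)\to[0,1]$ be continuous, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

Given $\rho\in I$ and $(z_n)\in B^{\Z}$, define
\[
\rho_n=\rho\beta^n,\qquad a_n=-\eps\,(\sgn J)^n\chi(\rho_n/\delta),\qquad T_n=T(z_n,\rho_n,a_n).
\]
There is $n_0$, independent of $\rho$ and $(z_n)$, such that $T_n=\id$ for $n\le n_0$. Put
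\[
H_n=T_{n+1}\circ T_{n+2}\circ\cdots,\qquad g=f\circ H_{n_0},\qquad x_n=g^n(x(g)).
\]
The twists with $\rho_n\ge2\delta$ are trivial, so $g\in\G_\delta$. The map
\[
(\rho,(z_n))\longmapsto\big(\hat R(g),(H_n(x_n))\big)
\]
is a continuous map of $I\times B^\Z$ into itself, with the product topology. By the Schauder--Tychonoff theorem it has a fixed point. From now on we work at this fixed point, so that
\begin{equation}\label{eq:fixed}
\rho=\hat R(g),\qquad z_n=H_n(x_n)\quad(n\in\Z).
\end{equation}

\medskip
\noindent\textbf{(2) The chords.}
We choose a point $y_0\in\sigma$ and a set of times $\mathcal N$, and write $y_n=g^n(y_0)$ and $\ell_n=|x_n-y_n|$. There are two cases.

\emph{Case 1: $\rho=R(g)$.} Let $y_0=y(g)$ and $\mathcal N=\Z$.

\emph{Case 2: we are assuming \textup{(B)}, and $\rho=\delta<R(g)$.} Let $\mathcal N=\{n\ge0\}$. The function
\[
y'\longmapsto\max_{n\ge0}\beta^{-n}|x_n-g^n(y')|
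\]
is continuous on $\sigma$ and vanishes at $x(g)$. It exceeds $\delta$ at $y(g)$, because by (B) the negative times contribute at most $\delta^{3/2}$ to $R(g)$. Let $y_0$ be a point where it equals $\delta$.

In both cases, for all $n\in\mathcal N$, we have $x_n,y_n\in D$ and:
\begin{enumerate}
\item[(i)] $\ell_n\le\rho_n$, with equality for some $n=n^*$;
\item[(ii)] if $\rho_n>\delta$, then $\ell_n\le\delta^{3/2}$;
\item[(iii)] if $\rho_n\le\delta$, then $\ell_{n+j}\le\rho_{n+j}$ for $|j|\le N(\rho_n)$.
\end{enumerate}
For (ii), note that under (B) we have $\rho\le\delta$, so $\rho_n>\delta$ implies $n<0$. Item (iii) needs an argument only in Case 2, when $m=n+j<0$. There $N(\rho_n)\le\kappa\log(1/\delta)+n$, so $|m|\le\kappa\log(1/\delta)$ and
\[
\ell_m\le\Theta^{|m|}\delta^2\le\delta\le\rho_m .
\]
By (i) and (ii) we have $\rho_{n^*}\le\delta$, and hence $|a_{n^*}|=1$.

\medskip
\noindent\textbf{(3) The area formula.}
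Let $c_n$ be the segment from $x_n$ to $y_n$, and let $\Gamma_n=g^{-n}(c_n)$. Let $\sigma'$ be the part of $\sigma$ from $x_0$ to $y_0$. By \eqref{eq:homotopy},
\[
\|w(\Gamma_n-\sigma')\|_1\le|J|^{-n}\big(\operatorname{length}g^n(\sigma')\big)^2\longrightarrow0\qquad(n\to+\infty).
\]
In Case 1 we have in the same way $\|w(\Gamma_n-\gamma)\|_1\to0$ as $n\to-\infty$. Since $w(\Gamma_n-\Gamma_{n+1})=(g^{-n-1})_*S(g,c_n)$, telescoping gives, in $L^1$,
\begin{equation}\label{eq:area}
\sum_{n\in\mathcal N}(g^{-n-1})_*S(g,c_n)=
\begin{cases}
\eps\,\mathbf 1_{L(g)}&\text{in Case 1},\\
w(c_0-\sigma')&\text{in Case 2}.
\end{cases}
\end{equation}

We now separate the contributions of the factors of $g$. Put $P_m=f\circ T_{n_0}\circ\dots\circ T_m$ and $c_n^m=H_m[c_n]$. Then $P_{n_0}=f$, $c_n^{m-1}=T_m[c_n^m]$ and $\ell_n/2\le|c_n^m|\le2\ell_n$. The paths $P_m(c_n^m)$ all join $x_{n+1}$ to $y_{n+1}$. They converge uniformly to $g(c_n)$ as $m\to\infty$, with bounded Lipschitz constants. Telescoping again,
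\begin{equation}\label{eq:factors}
S(g,c_n)=S(f,c_n^{n_0})+\sum_{m>n_0}(P_{m-1})_*S(T_m,c_n^m).
\end{equation}
Write
\[
(g^{-n-1})_*S(g,c_n)=U_n+E_n,
\]
where $U_n$ comes from the term $m=n$ of \eqref{eq:factors} and $E_n$ from all the others. If $n\le n_0$, then $U_n=0$.

\medskip
\noindent\textbf{(4) The main terms.}
By \eqref{eq:fixed}, the segment $c_n^n$ starts at the centre of $T_n$. Its length $\ell'$ is at most $2\rho_n$. In polar coordinates $(t,\vartheta)$ about $z_n$, with $\vartheta=0$ along the segment, its image is the curve
\[
\vartheta=a_n\rho_n^{s-1}\varphi(t/\rho_n),\qquad0\le t\le\ell'.
\]
The angle is monotone along this curve. So $S(T_n,c_n^n)$ is $\sgn a_n$ times the indicator function of the region between the curve and the ray through its endpoint.

For $n=n^*$ we have $\ell'\ge\rho_n/2$ and $|a_n|=1$. The region then contains a sector of radius $\rho_n/4$ and angle $\rho_n^{s-1}$, whose area is $\rho_n^q/32=|J|^n\rho^q/32$.

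The map $g^{-n-1}\circ P_{n-1}$ has Jacobian $J^{-n}$. By the choice of the sign of $a_n$,
\begin{equation}\label{eq:mainterms}
U_n=-\eps\,\mathbf 1_{X_n}\ \text{ for some sets }X_n,\qquad\area X_{n^*}\ge\rho^q/32 .
\end{equation}

\medskip
\noindent\textbf{(5) The error terms.}
Put $\lambda_n=\ell_n/\rho_n\le1$ and $\theta=\beta^{2-s}$. Let $I_n$ be the set of $m\ne n$ for which $T_m\ne\id$ and the support of $T_m$ meets $c_n^m$. The other terms with $m\neq n$ in \eqref{eq:factors} vanish. By \eqref{eq:sliver} and \eqref{eq:twist}, for $m\in I_n$,
\[
\|S(T_m,c_n^m)\|_1\le C\ell_n\min\{\ell_n^2\rho_m^{s-2},\rho_m^s\}\le C\lambda_n\,\rho_n^q\,\theta^{|m-n|}.
\]
Here the first bound in the minimum is used for $m<n$ and the second for $m>n$. Also $\|S(f,c_n^{n_0})\|_1\le C\ell_n^3$. Since $|J|^{-n}\rho_n^q=\rho^q$, we get
\begin{equation}\label{eq:error}
\|E_n\|_1\le C\rho^q\Big(\lambda_n^q\,\ell_n^{2-s}+\lambda_n\sum_{m\in I_n}\theta^{|m-n|}\Big).
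\end{equation}

If $\rho_n>\delta$, then by (ii) the bracket in \eqref{eq:error} is at most $C\lambda_n\le C\delta^{3/2}/\rho_n$. The sum over these $n$ is at most $C\delta^{1/2}$.

Now let $\rho_n\le\delta$ and $N=N(\rho_n)$. The first term of the bracket is at most $\rho_n^{2-s}$. If every $m\in I_n$ has $|m-n|>N/M$, then the second term is at most $C\theta^{N/M}$.

Otherwise take $m\in I_n$ with $|m-n|\le N/M$. The support of $T_m$ lies within $C\rho_m$ of $x_m$, and $c_n^m$ lies within $C(\rho_n+\rho_m)$ of $x_n$. Hence
\[
|x_m-x_n|\le C\rho_n\beta^{-N}\le\rho_n^{1/2}.
\]
By (iii), Lemma \ref{lem:return} applies to $x_n$ and $y_n$, and gives $\lambda_n\le C\beta^{N/8}$.

In either case the bracket is at most $C\rho_n^{\kappa'}$, for a constant $\kappa'\in(0,\frac12)$. The $\rho_n$ form a geometric sequence, so
\begin{equation}\label{eq:total}
\sum_{n\in\mathcal N}\|E_n\|_1\le C\delta^{\kappa'}\rho^q\le\rho^q/100,
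\end{equation}
provided $\delta_0$ is small.

\medskip
\noindent\textbf{(6) The contradiction.}
In Case 1, multiply \eqref{eq:area} by $\eps$ and integrate over the plane. By \eqref{eq:mainterms} and \eqref{eq:total},
\[
0<\area L(g)\le-\rho^q/32+\rho^q/100<0,
\]
which is absurd.

In Case 2 we have $\rho=\delta$. The right side of \eqref{eq:area} vanishes outside the convex hull of $L(g)$, whose area is at most $\pi\delta^4$. Multiplying by $-\eps$ and integrating over the complement of this hull, we get
\[
0\ge\delta^q/32-\pi\delta^4-\delta^q/100 .
\]
Since $q<3$, this is false for small $\delta$.
\end{proof}

\section{Homoclinic tangencies}

We use the standard persistence of hyperbolic sets \cite[Sections 6.4, 18.2 and 19.1]{KH}. For $g$ in a $C^1$ neighborhood of $f$ there is an embedding $h_g$ of $K$, continuous in $g$, that conjugates $f$ to $g$ on a hyperbolic set. The maps $h_g$ are H\"older, with constant and exponent $\omega>0$ independent of $g$. The local stable and unstable manifolds of $h_g(K)$ have uniform size, are uniformly transverse, and are uniformly contracted by forward and backward iteration respectively. In this section constants may also depend on $K$.

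\begin{proof}[Proof of Theorem \ref{thm:tangency}]
We may assume that $f$ has no tangency. Let $Q=Q(x,x')$ be a folded rectangle of diameter $\eta$, and let $L\subset Q$ be the corresponding lobe. Its stable side is transverse to $W^u$, so it meets $\partial Q$ only at the corners of $L$.

For $g$ near $f$, the rectangle $Q(g)=Q(h_g(x),h_g(x'))$ has diameter at most $C_1\eta^\omega$, for some constant $C_1$. Define $\delta$ by $\delta^2=C_1\eta^\omega$. If $\eta_0$ is small, then $\delta\le\delta_0$, and $Q(g)$ is defined and contained in $D$ for all $g\in\G_\delta$.

Suppose that no map in $\G_\delta$ has a tangency. The sides of $Q(g)$ are the continuations of the sides of $Q$, so $L(g)\subset Q(g)$ by Subsection \ref{ss:cont}. Hence $\diam L(g)\le\delta^2$. The corners of $L(g)$ lie on one local unstable manifold of $h_g(K)$, so $\ell_n(g)\le C\delta^2\le\delta^{3/2}$ for $n\le0$. This is statement (B), which contradicts Proposition \ref{prop:main}.

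So some $g\in\G_\delta$ has a tangency, and
\[
\|g-f\|_{C^r}\le C\delta^{s-r}\le C\eta^{\omega(s-r)/2}.
\]
The finite compositions in \eqref{eq:family} are as smooth as $f$ and converge to $g$ in $C^r$. Applying Lemma \ref{lem:local}(1) to them completes the proof.
\end{proof}

Corollary \ref{cor:dichotomy} follows at once.

\begin{proof}[Proof of Corollary \ref{cor:fold}]
We may assume that $f$ has no tangency. Let $z$ be a homoclinic point on the given stable branch. Since $f$ is chaotic, there is a homoclinic point $z'$ on the unstable branch of $c$. The closure $K$ of the orbits of $z$ and $z'$ is a hyperbolic set. For large $n$ and $m$, the rectangle
\[
Q_{n,m}=Q\big(f^{2n}(z),f^{-2m}(z')\big)
\]
has a corner at $p$ and a side in $W^u_{\rm loc}(p)$. Its diameter tends to $0$ as $n,m\to\infty$.

Fix $m$. Replacing $\alpha$ by a short subarc of a backward iterate under $f^2$, we may assume that $c$ is interior to this side. For all large $n$, a subarc of $\alpha$ through $c$ lies in $Q_{n,m}$ and has both endpoints on the opposite unstable side. Together with an arc $\gamma$ of that side it bounds a disc $V\subset Q_{n,m}$.

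Some cut splits a subarc of the interior of $\gamma$, so it crosses $\gamma$ transversely and enters $V$. It must leave $V$, and it cannot meet $\alpha$, so it leaves through $\gamma$. This produces a lobe in $V$, and $Q_{n,m}$ is folded. Now apply Theorem \ref{thm:tangency}.
\end{proof}

\section{The absence of robust chaos}

We will use the following remark twice.
\begin{enumerate}
\item[($*$)] No compact arc $\sigma\subset W^s\cap D$ is split by a cut.
\end{enumerate}
Indeed, if $\tau$ splits $\sigma$, then $\sigma$ meets $\tau$ and is not contained in it. Both are arcs of the injectively immersed curve $W^s$, so $\sigma$ contains an endpoint of $\tau$. That endpoint is outside $D$.

\subsection{Thin lobes}

\begin{lem}\label{lem:thin}
Suppose that every map in $\G_\delta$ is chaotic. For each $\eta>0$ there is $n_1\ge0$ such that, for every $g\in\G_\delta$, the corners of any lobe of $g$ contained in $g^{n_1}(D)$ are at distance less than $\eta$.
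\end{lem}

\begin{proof}
Otherwise there are maps $g_k\to g$ in $\G_\delta$ and lobes $L_k\subset g_k^k(D)$ whose corners are at distance at least $\eta$. Let $\gamma_k$ and $\sigma_k$ be the sides of $L_k$.

Consider the set of points of $L_k$ that are at least as close to $\gamma_k$ as to $\sigma_k$. Each of its points is joined to a nearest point of $\gamma_k$ by a segment within the set, so it is a continuum. The same is true with $\gamma_k$ and $\sigma_k$ exchanged. These two continua cover $L_k$, and a disc is unicoherent. So their intersection $Z_k$ is a continuum, and it contains both corners.

For $z\in Z_k$, the disc about $z$ of radius $d(z,\sigma_k)$ lies in $L_k$. Since $\area L_k\le|J|^k\area D$, these radii tend to $0$ uniformly.

Passing to a subsequence, $Z_k$ converges in the Hausdorff metric to a continuum $Z$ with $\diam Z\ge\eta$. It lies in $\bigcap_mg^m(D)$, so a cut of $g$ splits two of its points. These two points are limits of points of $\sigma_k$. For large $k$, a nearby cut of $g_k$ therefore splits $\sigma_k$. This contradicts ($*$).
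\end{proof}

\subsection{Short lobes}

\begin{lem}\label{lem:short}
Suppose that $f$ is chaotic and has no tangency. Then $f$ has a lobe $L_0\subset\Int D$. Let $\delta$ be small, and suppose that every map in $\G_\delta$ is chaotic and has no tangency. Then for each $\eta>0$ there is a lobe $L$ such that, for all $g\in\G_\delta$, we have $L(g)\subset L_0(g)\subset D$, and the unstable side of $L(g)$ is a subarc of the unstable side of $L_0(g)$ of length less than $\eta$.
\end{lem}

\begin{proof}
An arc of an unstable branch is split by a cut, so there is a nonperiodic homoclinic point $z$. Let $k$ be twice the period of $p$. The stable and unstable arcs from $z$ to $f^k(z)$ meet in finitely many points, and two intersections that are consecutive on the stable arc are the corners of a lobe. A forward iterate $L_0$ of this lobe has its boundary in $\Int D$, so it lies in $\Int D$. For small $\delta$ we have $L_0(g)\subset D$ for all $g\in\G_\delta$. Let $\gamma_0(g)$ be its unstable side.

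Call a stable arc a \emph{chord} of $L_0(g)$ if it lies in an active branch, its endpoints are in $\gamma_0(g)$, and the rest of it is in $\Int L_0(g)$. By Subsection \ref{ss:cont}, the chords for different maps in $\G_\delta$ are continuations of each other.

We claim that for each $g$ the endpoints of chords are dense in $\gamma_0(g)$. Any subarc of the interior of $\gamma_0(g)$ is split by a cut, which crosses it transversely. By the inclination lemma, the active stable branches accumulate in $C^1$ on every compact arc of $W^s$. So we may take this cut inside an active branch. It enters $L_0(g)$, and it must return to the boundary because its endpoints are outside $D$. It cannot first return at an interior point of the stable side. So it contains a chord with an endpoint in the given subarc, which proves the claim.

By continuity and the compactness of $\G_\delta$, there is a finite set of chords whose endpoints meet the interior of every subarc of $\gamma_0(g)$ of length $\eta$, for every $g\in\G_\delta$. Each chord cuts off a lobe from $L_0$. Let $L$ be one of these lobes that is minimal under inclusion. Distinct chords do not cross, so no endpoint of the finite set is interior to the unstable side of $L$. The same then holds for $L(g)$, and the lemma follows.
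\end{proof}

\subsection{Proof of Theorem \ref{thm:robust}}
Suppose that all perturbations in some $C^r$ neighborhood of $f$ are chaotic. Take $\delta$ so small that this neighborhood contains $\G_\delta$.

No map in $\G_\delta$ has a tangency. Otherwise Lemma \ref{lem:local}(2) would give a chaotic map with an arc in $W^s\cap W^u$. Such an arc lies in the attractor, and by ($*$) no cut splits it. In particular $f$ has no tangency, and we may assume that $\delta\le\delta_0$ and that Lemma \ref{lem:short} applies.

Let $n_1$ be given by Lemma \ref{lem:thin} for $\eta=\delta^{3/2}$. The maps $g^n$ with $n\le n_1$ are Lipschitz along the unstable side of $L_0(g)$, uniformly in $n$ and in $g\in\G_\delta$. So Lemma \ref{lem:short} gives a lobe $L$ with $L(g)\subset D$ and
\[
\ell_n(g)\le\delta^{3/2}\qquad\text{for all }n\le n_1\text{ and }g\in\G_\delta .
\]
For $n\ge n_1$ the lobe $g^n(L(g))$ lies in $g^{n_1}(D)$, so the same inequality holds by Lemma \ref{lem:thin}. This is statement (A), which contradicts Proposition \ref{prop:main}. The first assertion of the theorem follows.

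It remains to check that being chaotic is preserved by a conjugacy $h$ from $f$ to $g$ that is defined near the attractors and takes $p$ to its continuation. If $f$ is chaotic with respect to $D$, it is chaotic with respect to each trapping disc $D_k=f^k(D)$. Choose $k$ so that $h$ is defined on $D_{k-1}$.

Intersection numbers add up over subarcs. So if a cut for $D_k$ splits a set, then so does a subarc of it that lies in $D_{k-1}$ and has both endpoints outside $D_k$. Applying $h$, we see that $g$ is chaotic with respect to $h(D_k)$. It is then chaotic with respect to any smaller trapping disc $g^m(D)\subset h(D_k)$, and so with respect to $D$. \qed

\end{document}
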